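\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\RM{\mathbb{R}}
\def\CM{\mathbb{C}}
\def\HM{\mathbb{H}}
\def\ZM{\mathbb{Z}}
\def\eps{\varepsilon}
\def\BB{\mathcal{B}}
\def\Lout{\Lambda_{\rm out}}
\def\Lin{\Lambda_{\rm in}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\title{Positive loops of Legendrian fibers over fake projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colin, Ferrand and Pushkar proved that a fiber of $ST^*M$ lies in no positive Legendrian loop when $M$ is covered by $\RM^n$. The same is now known unless the universal cover is closed and has the integral cohomology ring of a compact rank one symmetric space. We prove a converse: a positive loop exists for every closed manifold of dimension other than $4$ which is homotopy equivalent to a simply connected compact rank one symmetric space. This determines which simply connected manifolds carry such a loop, apart from dimension $4$ and some exotic quaternionic homotopy types.
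\end{abstract}

\maketitle

\section{Introduction and formulation of the results}

\subsection{}
A wave front emitted from a point of $\CM P^m$ grows until it collapses onto the hyperplane at infinity. It comes out with the opposite coorientation and shrinks back to its source. The same motion is possible on any manifold obtained by closing up a disc bundle with a ball. But many manifolds homotopy equivalent to $\CM P^m$ are not of this form: they contain no submanifold which could play the role of the hyperplane.

We show that, in contact topology, the front can still be turned around.

\subsection{Positive isotopies}
All manifolds are smooth. Let $M$ be a connected manifold without boundary, of dimension $n\ge2$, and let $ST^*M$ be the space of its cooriented contact elements. A path of closed embedded Legendrian submanifolds is {\em positive} if a contact form defining the coorientation is positive on its velocity. A {\em positive loop} is a positive path which returns to the initial submanifold.

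Colin, Ferrand and Pushkar \cite[Theorem 2]{CFP} proved that no positive path joins two distinct fibers of $ST^*M$ if the universal cover of $M$ is $\RM^n$. Their hypothesis has been weakened twice. Suppose that a fiber lies in a positive loop. Chernov and Nemirovski \cite[Corollary 8.1]{CN} showed that the universal cover of $M$ is compact. Frauenfelder, Labrousse and Schlenk \cite[Theorem 1.13]{FLS} showed that it has the integral cohomology ring of a compact rank one symmetric space, or CROSS. This is the {\em contact Bott--Samelson theorem}; see also \cite{Da}.

\begin{example}\label{exdisc}
If the complement of a ball in $M$ is a disc bundle, then the fibers lie in positive loops. This covers the homotopy spheres of dimension $\neq4$ and the Eells--Kuiper projective planes of dimensions $8$ and $16$. In these cases the loop can be realized by a geodesic flow; see \cite[Chapter 7 and Appendix C]{Be}, \cite{FLS}, \cite{TZ}. To our knowledge, these were the only simply connected manifolds known to carry a positive loop of fibers.
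\end{example}

\begin{example}\label{exCP3}
For each $j\in\ZM$ there is a closed manifold homotopy equivalent to $\CM P^3$ with $p_1=(4+24j)x^2$, where $x$ generates $H^2$ \cite{Wa}. If the complement of a ball is a disc bundle, its base is a homotopy $\CM P^2$ and its Euler class is $\pm x$. The signature theorem then gives $p_1=3x^2+x^2$. So Example \ref{exdisc} applies only when $j=0$.
\end{example}

\subsection{Formulation of results}

\begin{thm}\label{thm1}
Let $M$ be a closed manifold of dimension $n\ne4$, homotopy equivalent to a simply connected CROSS. Then every fiber of $ST^*M$ lies in a positive loop, and any two fibers are joined by a positive path.
\end{thm}

We prove this under a weaker hypothesis. Fix a closed ball $B\subset M$ with center $o$, and put $X=M\setminus\operatorname{int}B$.

\begin{defi}
Let $M$ be closed and simply connected, with
$$H^*(M;\ZM)=\ZM[x]/(x^{m+1}),\qquad \deg x=d,\qquad m\ge2.$$
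We call $M$ {\em linear} if $X$ carries an oriented vector bundle $V$ of rank $d$, with Euler class $x$, which has a nowhere vanishing section over $\partial X$.
\end{defi}

The last condition is automatic if $V$ is defined on all of $M$. Hence $M$ is linear if $d=2$, and also if $M$ is homotopy equivalent to $\HM P^m$.

\begin{thm}\label{thm2}
Let $M$ be simply connected, of dimension $n\ge 2$, $n\neq4$. If $M$ is closed and has the integral cohomology ring of $\HM P^m$ for some $m\ge3$, assume that it is linear. The following are equivalent.

{\bf i).} A fiber of $ST^*M$ lies in a positive loop.

{\bf ii).} Two distinct fibers are joined by a positive path.

{\bf iii).} $M$ is closed and has the integral cohomology ring of a CROSS.
\end{thm}

In particular, the contact Bott--Samelson theorem is optimal for all simply connected manifolds whose dimension is not a multiple of $4$. The new implication is {\bf iii)} $\Rightarrow$ {\bf i)}. It comes from a statement in which positivity does not appear. Denote by $\Lout$ and $\Lin$ the Legendrian lifts of $\partial B$, cooriented out of $B$ and into $B$.

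\begin{thm}\label{thm3}
If $M$ is linear and $n\ge6$, then $\Lout$ and $\Lin$ are Legendrian isotopic in $ST^*(M\setminus\{o\})$.
\end{thm}

\begin{rem}
We do not know whether Theorem \ref{thm2} holds without its two restrictions. The undecided simply connected cases are the possible exotic copies of $S^4$ and $\CM P^2$, and the non-linear manifolds with the cohomology ring of $\HM P^m$, $m\ge3$. We also do not claim that our loops come from geodesic flows. Whether every simply connected cohomology CROSS has a metric for which all geodesics from some point return simultaneously is recorded as open in \cite{Ch}.
\end{rem}

\subsection{The method and its sources}
We replace the missing hyperplane by the zero set $Z$ of a section of $V$. In general $Z$ has too much homology in its middle dimension. We arrange that the front passes through $Z$ with one accident for each superfluous generator. The main observation is that each accident splits into a subcritical Legendrian surgery and the inverse of another one. Subcritical surgeries are flexible, and the two families can be cancelled.

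Legendrian ambient surgery is due to Dimitroglou Rizell \cite{DR}; see \cite{BST} for its description along cusp edges. Proposition \ref{cancel} is a variant of Courte's result on flexible Lagrangian $h$-cobordisms \cite{Co}, which builds on \cite{CE}. Lemma \ref{gauss} is a form of the known fact that a generating family trivializes the stable Gauss map \cite{Gi}. Lemma \ref{lefschetz} is a Lefschetz-type statement of a classical kind \cite{KM,Qu}. We prove the versions that we need.

\subsection{Organization of the paper}
Section \ref{sec2} deduces Theorems \ref{thm1} and \ref{thm2} from Theorem \ref{thm3}. Section \ref{sec3} deals with subcritical surgeries, and Section \ref{sec4} constructs a generating family by Morse theory. These two sections are independent of each other. They are combined in Section \ref{sec5}.

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec2}

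\subsection{A positive loop}\label{loop}
Let $L_t$, $t\in[0,1]$, be a Legendrian isotopy from $\Lout$ to $\Lin$ in $ST^*(M\setminus\{o\})$, stationary near its ends. Its fronts miss a smaller concentric ball $B'\subset B$. Fix a metric outside $B'$ which is rotationally symmetric on $B\setminus B'$, and let $\alpha$ be the associated contact form. Choose $C>0$ with $\alpha(\dot L_t)>-C$. Extend the metric over $B'$, rotationally symmetrically, so that $B$ has radius $R>C$. This does not change $\alpha$ along the $L_t$.

The cogeodesic flow $\Phi_t$ is the Reeb flow of $\alpha$. Hence $\Phi_{Ct}(L_t)$ is a positive path from $\Lout$ to $\Phi_C(\Lin)$. Now $\Phi_R(\Lin)$ is the fiber over $o$, and $\Phi_{2R}(\Lin)=\Lout$. Following the flow for a further time $2R-C$ closes the path into a positive loop through this fiber. (Adding a Reeb translation to gain positivity is a device already used in \cite[\S2]{CFP}.)

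\subsection{End of the proofs}
Diffeomorphisms of $M$ act transitively on pairs of distinct points, and their lifts preserve positivity. Since positivity is an open condition, a positive loop through a fiber can be perturbed to end at a neighboring fiber. So {\bf i)} gives a positive path between any two fibers. Conversely, {\bf ii)} gives positive paths in both directions between two fibers, hence {\bf i)}. The implication {\bf i)} $\Rightarrow$ {\bf iii)} follows from the results of \cite{CN} and \cite{FLS} quoted above.

Assume {\bf iii)}. If $M$ is a homotopy sphere, then $X$ is a disc, by the smooth Poincar\'e conjecture for $n\le3$ and $n=5$, and by the $h$-cobordism theorem for $n\ge6$. If $m=2$, so that $n=8$ or $16$, embed a sphere generating $H_d(M)$. The complement of a tubular neighborhood is contractible with simply connected boundary, hence a ball. In both cases $X$ is a disc bundle, and moving the front radially through the zero section carries $\Lout$ to $\Lin$. In the remaining cases $M$ is linear and $n\ge6$, so Theorem \ref{thm3} applies. By \ref{loop}, statement {\bf i)} holds.

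This proves Theorem \ref{thm2}, and Theorem \ref{thm1} follows. \qed

\section{Subcritical surgeries on Legendrian submanifolds}\label{sec3}

In this section $(Y,\xi)$ is a cooriented contact manifold of dimension $2N+1$. All contact charts preserve the coorientation.

\subsection{Doubles of domains}
Let $g$ be a function on an $N$-manifold $W$. The family $\tau^3/3-g(q)\tau$ generates
$$\Lambda_g=\{(q,p,u)=(q,-\tau\,dg(q),-\tfrac23\tau^3)\ :\ \tau^2=g(q)\}\subset J^1(W).$$
If $0$ is a regular value, this is an embedded Legendrian submanifold. It consists of the two sheets $\pm j^1(\frac23g^{3/2})$ over the domain $\{g\ge0\}$, joined along a cusp edge. We identify $W$ with the zero section.

\begin{lem}\label{domain}
Let $A\subset\{g\le0\}$ be compact, and let $0$ be a regular value of $g$ off $A$. For every neighborhood $\mathcal U$ of $A$ in $J^1(W)$, there is a neighborhood $U$ of $A$ in $W$ with the following property. Each smooth closed domain which agrees with $\{g\ge0\}$ outside a compact subset of $U$ determines, up to Legendrian isotopy supported in $\mathcal U$, a Legendrian $\Lambda_{g'}$ equal to $\Lambda_g$ outside $\mathcal U$. Isotopies of the domain supported in $U$ lift to Legendrian isotopies.
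\end{lem}

\begin{proof}
Let $U$ and $U'$ be the neighborhoods of $A$ of radii $\delta$ and $2\delta$. Fix $c>0$ such that, for small $\delta$, the set $\{|p|,|u|<c\}$ above $U'$ lies in $\mathcal U$. We allow those defining functions $g'$ of the domain which equal $g$ outside $U'$ and for which $|p|,|u|<c$ on $\Lambda_{g'}$ above $U'$. This is a convex condition on $g'^{3/2}$, whence uniqueness.

For existence, take any defining function $\tilde g$ equal to $g$ outside a compact subset of $U$. Put $g'=(\eps+(1-\eps)\zeta)^{2/3}\tilde g$, where $\zeta=0$ on $U$, $\zeta=1$ outside $U'$, and $|d\zeta|\le2/\delta$. Since $g\le O(\delta)$ on $U'$, the $C^1$-norm of $g'^{3/2}$ is $O(\delta^{1/2})$ on $U'\setminus U$. On $U$ it is $O(\eps)$. The construction works with a parameter.
\end{proof}

\subsection{Surgery discs}
A {\em surgery disc of index $\lambda$} for a closed Legendrian $\Lambda\subset Y$ consists of:
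\begin{itemize}
\item a pair $(W,g)$, with $0$ a regular value, and a $\lambda$-disc $\Delta\subset\{g\le0\}$ which meets $\{g=0\}$ transversally, exactly along its boundary;
\item a contact embedding into $Y$ of a neighborhood of $\Delta$ in $J^1(W)$, under which the preimage of $\Lambda$ is $\Lambda_g$.
\end{itemize}
To perform the surgery, attach a thin handle to $\{g\ge0\}$ along $\Delta$ and apply Lemma \ref{domain}. Topologically, $\Lambda$ is surgered along $\partial\Delta$, framed by $\partial_\tau$ and the normal bundle of $\Delta$ in $W$.

The standard model is
\begin{equation}\label{model}
g_t(q)=|a|^2-|b|^2+t,\qquad q=(a,b)\in\RM^\lambda\times\RM^{N-\lambda}.
\end{equation}
By Lemma \ref{domain}, passing from $t<0$ to $t>0$ near the origin is a surgery of index $\lambda$, and every surgery takes this form after its core is shrunk. Thus a surgery leaves a {\em box} $\BB=\{|q|,|p|,|u|\le R\}$, with $R$ small, in which the new Legendrian is $\Lambda_{g_t}$ with $0<t\ll R^2$. This part of the Legendrian is a tubular neighborhood of the belt sphere $\{a=0\}$. Making $t$ negative near the origin undoes the surgery.

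Let $\Pi=\{b=b_1e_1,\ b_1\ge0\}$, a half-space in the zero section of the box. A surgery disc $\Delta$ of index $\lambda+1$ has {\em straight boundary} in $\BB$ if $\partial\Delta\cap\BB=\Pi\cap\{g_t=0\}$. It is {\em straight} in $\BB$ if $\Delta\cap\BB=\Pi\cap\{g_t\le0\}$ and the two charts differ there by a diffeomorphism of the bases which matches the functions near their zero sets.

\medskip

Every smooth isotopy of $\Lambda$ extends to a contact isotopy of $Y$ preserving $\Lambda$. So the boundaries of surgery discs can be moved at will, without changing the isotopy class of the result.

A framing of a sphere $\sigma\subset\Lambda$ trivializes $T\Lambda|_\sigma$, the first framing vector being used to trivialize $T\sigma\oplus\RM$. It therefore trivializes $\xi|_\sigma=T\Lambda|_\sigma\otimes\CM$. We call $\sigma$ {\em formally fillable} if this trivialization of $\xi$ extends over some singular disc in $Y$ bounded by $\sigma$.

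\begin{lem}\label{hp}
Consider surgery discs of index $\mu\le N-1$.

{\bf i.} Disjoint formally fillable $(\mu-1)$-spheres bound disjoint surgery discs.

{\bf ii.} Take disjoint surgery discs and disjoint boxes. Suppose that each boundary sphere misses all the boxes, except possibly one in which it is straight, and that no box meets two of the spheres. After a contact isotopy preserving $\Lambda$ and the spheres, each disc is straight in the box which its boundary meets, and misses the others.
\end{lem}

\begin{proof}
By the Legendrian neighborhood theorem, a framed sphere determines the germ of a surgery disc along its boundary, uniquely up to a contact isotopy fixing $\Lambda$ pointwise. The coordinate frame of $\xi$ along the boundary is homotopic to the one defined by the framing. Indeed, $\partial_\tau$ is proportional to $i$ times the normal of $\partial\Delta$ in $\Delta$.

A {\em formal extension} of the germ is an extension to a map of the disc into $Y$, together with a trivialization of $\xi$ over it. Since $\mu\le N-1$, generic formal extensions, and generic paths of them, are embedded, mutually disjoint, and disjoint from $\Lambda$ off the boundary. They define normally framed formal isotropic embeddings, because the space of $\mu$-frames in $\RM^{2N+1}$ is $(\mu+1)$-connected. Gromov's $h$-principle for subcritical isotropic embeddings holds in relative, $C^0$-dense and one-parametric form \cite[Theorem 7.11]{CE}. With the isotropic neighborhood theorem, it turns formal extensions into surgery discs, and homotopies between surgery discs into contact isotopies fixing $\Lambda$. This gives {\bf i}.

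For {\bf ii}, a straight piece of the boundary is a disc. So we can make the framing and the germ standard along it; orientations are matched by reflecting a direction of $W$ normal to $\Delta$. The half-disc $\Pi\cap\{g_t\le0\}$ retracts onto this piece, so the formal extension can be made standard there. The rest of it is pushed out of the boxes, radially from generic points. Now apply the $h$-principle.
\end{proof}

\subsection{Cancellation}

\begin{prop}\label{cancel}
Let $3\le\lambda\le N-2$. Let $\Lambda'$ be obtained from $\Lambda$ by $r$ disjoint surgeries of index $\lambda$, with belt spheres $\beta_i$. Let $\Lambda''$ be obtained from $\Lambda'$ by surgeries along disjoint discs $\Delta_1,\dots,\Delta_r$ of index $\lambda+1$. Suppose that $\Lambda$ and $\Lambda''$ are connected and simply connected, and that the matrix $(\partial\Delta_j\cdot\beta_i)$ is invertible over $\ZM$. Then $\Lambda''$ is Legendrian isotopic to $\Lambda$.
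\end{prop}

\begin{proof}
{\bf Step 1.} Handle slides can be realized. Perform the surgeries along $\Delta_2,\dots,\Delta_r$ first. In the resulting Legendrian, slide $\partial\Delta_1$ across the belt sphere of the second handle, ending outside the $r-1$ new boxes. By Lemma \ref{hp}, move all of $\Delta_1$ off these boxes, and then undo the $r-1$ surgeries. We get a new system of discs on $\Lambda'$, with the same result up to isotopy, in which $[\partial\Delta_1]$ is replaced by $[\partial\Delta_1]\pm[\partial\Delta_2]$. So we may assume that the matrix is the identity.

\smallskip
{\bf Step 2.} By the Whitney trick \cite[Theorem 6.6]{Mi}, we isotope the spheres $\partial\Delta_j$ in the simply connected manifold $\Lambda'$ until $\partial\Delta_j$ meets $\beta_j$ transversally in one point and misses the other $\beta_i$. When $\lambda=N-2$, this requires the complement of the $\partial\Delta_j$ to be simply connected. It is so, being the complement of some circles in $\Lambda''$, which has dimension at least $5$.

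Let $\BB_i$ be the box around $\beta_i$. By a further isotopy and Lemma \ref{hp}, each $\Delta_i$ is straight in $\BB_i$ and misses the other boxes. The sets $\BB_i\cup\Delta_i$ are then disjoint, and we treat them one at a time.

\smallskip
{\bf Step 3.} The charts of $\BB$ and $\Delta$ glue to a single chart, defined near $\BB\cup\Delta$ in some $J^1(W)$, in which $\Lambda'$ is a double. Let $t$ decrease to $0$ near the origin of the box, while $\Delta$ grows along $\Pi$. As long as $t>0$, this is an isotopy of the Legendrian together with its surgery disc. In the limit we get a function $g$ with one Morse point on its zero level, and a compact set $A\subset\{g\le0\}$, the limit of the discs.

Apply Lemma \ref{domain} to $g$ and $A$. The Legendrian $\Lambda$ corresponds to the domain obtained by lowering $g$ slightly near the origin. The Legendrian $\Lambda''$ corresponds to this domain with a $\lambda$-handle and a $(\lambda+1)$-handle attached inside $U$. The second handle runs exactly once over the first, so the two domains are isotopic in $U$.
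\end{proof}

\subsection{Formal fillings from generating families}
Let $E\to M'$ be a sphere bundle over an $n$-manifold, with vertical tangent bundle $T^vE$. Let $F\colon E\to\RM$ be such that $(F,d_vF)$ is transverse to zero. Its zero set $\Lambda$ is mapped to $Y=ST^*M'$ by the differential of $F$ along the base, and we assume that this is an embedding. The normal bundle of $\Lambda$ in $E$ is identified, by the derivative of $(F,d_vF)$, with $\mathcal N=\RM\oplus T^vE$. The bundle $\mathcal N$ is defined on all of $E$.

\begin{lem}\label{gauss}
Let $\sigma\subset\Lambda$ be a framed sphere of dimension at most $n-3$ which bounds a singular disc in $E$. Trivialize $\mathcal N$ over this disc. If the resulting trivialization of $TE|_\sigma=T\Lambda|_\sigma\oplus\mathcal N|_\sigma$ extends stably over the disc, then $\sigma$ is formally fillable.
\end{lem}

\begin{proof}
The function $\varrho F$ on $\mathcal E=E\times\RM_{>0}$ generates the Lagrangian cone $L=\Lambda\times\RM_{>0}\subset T^*M'$. Write $T\mathcal E=TM'\oplus\mathcal N$. Along $L$, let $S$ be the Hessian of $\varrho F$, defined with the Levi-Civita connection of $M'$ and viewed as a symmetric endomorphism. Its vertical component $S_v\colon T\mathcal E\to\mathcal N$ is onto, with kernel $TL$.

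Let $P_\nu$ be the identity on $TM'$ and multiplication by $\nu\in[0,1]$ on $\mathcal N$. Then $P_\nu+iS$ is invertible on $T\mathcal E\otimes\CM$. Indeed, if it kills $z$, then the real part of $\langle(P_\nu+iS)z,z\rangle$ gives $P_\nu z=0$. So $z$ is vertical and $Sz=0$, and $z=0$ because $S_v$ is onto and $S$ is symmetric.

The map $P_1+iS$ is homotopic to the identity. The map $P_0+iS$ is block triangular. Its diagonal blocks are the canonical isomorphism
$$c\colon TL\otimes\CM=\xi\oplus\CM\longrightarrow TM'\otimes\CM$$
and $iS_v$ on the normal bundle. Hence the complexification of the given frame of $T\mathcal E|_\sigma$ is homotopic to the sum of the image under $c$ of the frame of $TL$ and of the frame of $\mathcal N$. The hypothesis now says that the former extends stably over the projection of the disc to $M'$.

Since $\pi_{\dim\sigma}(S^{n-1})=0$, this projection lifts to a disc in $Y$ bounded by $\sigma$. The isomorphism $\xi\oplus\CM=TM'\otimes\CM$ holds on all of $Y$, and $\pi_{\dim\sigma}U(n-1)$ is stable. So the frame of $\xi$ extends.
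\end{proof}

\section{Morse theory for sections of $V$}\label{sec4}

From now on $M$ is linear and $n\ge6$. The degree $d$ is even, and we write $n=2k+d$, with $k\ge2$. We fix a metric on $V$.

\subsection{The zero set}
Let $s$ be a section of $V$, transverse to zero and nowhere zero on $\partial X$. Put $Z=s^{-1}(0)$. After scaling $s$, we identify a tubular neighborhood $T$ of $Z$ with the unit disc bundle of $V|_Z$, in such a way that $s$ is the fiber coordinate $y$. Let $P=X\setminus\operatorname{int}T$, a cobordism from $\partial T$ to $\partial X$.

\begin{lem}\label{lefschetz}
One can choose $s$ so that $P$ is built on $\partial T$ with handles of index at least $k+1$.
\end{lem}

\begin{proof}
Take an ordered handle decomposition, and suppose that the first handle has index $i\le k$. Generically its attaching sphere projects to an embedded sphere in $Z$. Extend its core radially to a disc $D$ with $\partial D\subset Z$. Trivialize $V$ near $D$ so that $s=(s_1,s')\in\RM\times\RM^{d-1}$, with $s'=0$ on $D$ and $s_1>0$ on its interior.

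Along $\partial D$, the derivative of $s'$ maps the normal bundle of $D$ onto $\RM^{d-1}$. This surjection extends over $D$, because the space of $(d-1)$-frames in $\RM^{n-i}$ is $(2k-i)$-connected. Change $s'$ near the interior of $D$ so that it has this normal derivative. No zero of $s$ is created. Near $D$, the set $\{s'=0\}$ is now a manifold of dimension $2k+1$, containing $D$, in which $Z$ is the hypersurface $s_1=0$. Lower $s_1$ near $D$, so that the region $\{s_1\le0\}$ of this manifold acquires a handle with core $D$.

The new zero set $Z'$ is obtained from $Z$ by surgery. A regular neighborhood of the trace is $T$ with the $i$-handle attached. It is also a tube around $Z'$ with one handle of index $2k+1-i\ge k+1$. So we have traded a handle of index at most $k$ for one of index at least $k+1$. Reorder and repeat.
\end{proof}

We fix such a section. The inclusion $Z\to X$ is $k$-connected, so $Z$ is connected and simply connected. The manifold $\partial T$ is simply connected too; when $d=2$, this holds because the Euler class takes the value $1$ on $\pi_2(Z)$. Hence $P$ is simply connected.

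We have $H^*(X)=\ZM[x]/(x^m)$, so $X$ satisfies Poincar\'e duality in dimension $2k$. As $[Z]$ is dual to $x$, the inclusion $Z\to X$ has degree one. It follows in the usual way that $H_*(Z)\to H_*(X)$ is onto, that its kernel $K$ is free and concentrated in degree $k$, and that the intersection form of $Z$ is unimodular on $K$. Consequently $H_*(P,\partial T)=H_*(X,Z)$ is concentrated in degree $k+1$, and
$$\pi_{k+1}(P,\partial T)=H_{k+1}(P,\partial T)=K.$$
Let $r$ be the rank of $K$.

\subsection{Two families of discs}
We write $y=\rho v$, with $\rho\ge0$ and $|v|=1$.

\begin{lem}\label{discs}
There are $2r$ disjoint embedded $(k+1)$-discs $D_1^\pm,\dots,D_r^\pm$ in $P$, with boundaries in $\partial T$, and points $z_1,\dots,z_r\in Z$ with the following properties.

{\bf i.} Each of the two families is the set of cores of a handle decomposition of $P$ on $\partial T$, with no other handles.

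{\bf ii.} The projections $S^\pm\subset Z$ of the sets $\bigcup_i\partial D_i^\pm$ meet only at the $z_i$.

{\bf iii.} Near $z_i$ there are coordinates $w=(a,b)\in\RM^k\times\RM^k$ on $Z$ and an oriented orthonormal trivialization of $V$ such that the only boundaries above this neighborhood are
$$\partial D_i^-=\{b=0,\ v=e_1\},\qquad \partial D_i^+=\{a=0,\ v=-e_1\}.$$
\end{lem}

\begin{proof}
Represent two dual bases of $K$ by maps of discs into $(P,\partial T)$. Their boundaries project to two algebraically dual families of immersed $k$-spheres in $Z$. A homotopy makes the families geometrically dual, intersections within each family being allowed. For $k\ge3$ this is the Whitney trick, and for $k=2$ it is Casson's finger move lemma \cite[\S1.5]{FQ}. Lift the homotopy to $\partial T$. As the fibers are connected, we can arrange {\bf ii} and {\bf iii}. Generically the boundaries are embedded and disjoint, since $\dim\partial T\ge2k+1$.

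Suppose that the discs of one family are embedded and disjoint. They represent a basis of $H_*(P,\partial T)$, so the complement of the corresponding handles is a simply connected $h$-cobordism of dimension at least $6$. It is a product, which gives {\bf i}. If $d\ge4$, general position makes all $2r$ discs embedded and disjoint, and we are done.

Let $d=2$, so that $\dim P=2(k+1)$. Pushing a finger of $\partial D_i^-$ through $\partial D_j^-$, along an arc in $\partial T$, changes the intersection number $D_i^-\cdot D_j^-$ by either sign, as we wish. We choose the arcs so that their projections avoid $S^+$ and the neighborhoods of the $z_l$. Self-intersection numbers are changed by adding interior kinks. So all these numbers can be made zero, and the Whitney trick makes the $D_i^-$ embedded and disjoint.

Their complement in $P$ is homotopy equivalent to $\partial X=S^{n-1}$. Hence the spheres $\partial D_j^+$ bound discs in this complement. The classes of these discs in $H_{k+1}(P,\partial T)=K$ are determined by their boundaries, so they still form a basis. Repeat the previous argument for them inside the complement.
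\end{proof}

\subsection{Removing the critical points}
Put $Q(w)=|a|^2-|b|^2$.

\begin{prop}\label{function}
There are a function $\phi$ on $X$ and a section $s$, with zero set $Z$ and equal to $y$ near $Z$, such that:

{\bf i.} The functions $h_\pm=\phi\pm|s|$ have no critical point in $X\setminus Z$. They satisfy $h_\pm=\pm2$ on $\partial X$ and $|h_\pm|<2$ in the interior, and $\phi=0$ near $\partial X$.

{\bf ii.} At each point of $Z$ other than the $z_i$, either $d\phi|_{TZ}\ne0$ or $\partial_y\phi=0$.

{\bf iii.} Near $z_i$ we have $\phi=Q(w)+2y_1$.
\end{prop}

\begin{proof}
{\bf Step 1.} Choose functions $\ell_\pm\colon X\to[0,2]$, equal to $\rho$ on $T$ and to each other near $\partial X=\ell_\pm^{-1}(2)$, whose only critical points in $P$ are Morse points $c_i^\pm$ of index $k+1$ with descending discs $D_i^\pm$. Choose $\psi\colon Z\to\RM$ equal to $Q$ near each $z_i$, positive on the rest of $S^-$ and negative on the rest of $S^+$. Let $\omega(\rho)$ be a cut-off function equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. Rescaling $\psi$ and $w$, we may assume $|\psi|<1$ and $|\omega'\psi|<1$. Let $\chi\colon Z\to[0,1]$ be equal to $1$ near the $z_i$ and supported where $\psi=Q$ and Lemma \ref{discs} {\bf iii} holds. Fix $0<c_0<\frac12$ such that $|\psi|\ge c_0$ on the part of $S^\pm$ where $\chi<1$.

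Take a compactly supported function $\mu_0\ge0$ on $[0,\infty)$, equal to $2\rho$ near $0$, such that
$$\mu_0'>1\text{ on }[0,1),\qquad -1<\mu_0'<1\text{ on }(1,\infty),\qquad\mu_0''(1)<0.$$
Put $\mu(\rho)=\delta\mu_0(\rho/\delta)$ and $\kappa=\mu(\delta)-\delta>0$. We take $\delta$ small; in particular $\mu$ is supported in $[0,\frac12]$ and $\kappa+3\delta<c_0$. Define
$$\phi_0=\omega(\rho)\,\psi+\chi\,\mu(\rho)\,v_1\ \text{ on }T,\qquad\phi_0=0\ \text{ on }P,\qquad\tilde h_\pm=\phi_0\pm\ell_\pm .$$
The function $\phi_0$ is smooth and satisfies {\bf ii} and {\bf iii}.

Let us find the critical points of $\tilde h_-$ in $T\setminus Z$. Outside the support of $\chi\mu$, the radial derivative is negative. On this support, $\tilde h_-=Q+\chi\mu v_1-\rho$. For small $\delta$, its $w$-derivative vanishes only at $w=0$. There we need $\mu'v_1=1$, which forces $\mu>0$, then $v=e_1$, and then $\rho=\delta$. So there is one critical point $c_i'$ above each $z_i$, with value $\kappa$. Its Hessian is positive in $a$ and negative in $b$ and $y$.

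\smallskip
{\bf Step 2.} We cancel $c_i'$ against $c_i^-$. Extend $D_i^-$ radially into $T$ as far as $\rho=\delta$, obtaining a disc $\widehat D$ with $c_i'$ on its boundary. On $\widehat D\cap T$ we have $\partial_\rho\tilde h_-<0$, except where $\rho=\delta$ and $\chi=1$. On $\partial\widehat D$ we have
$$\tilde h_-=\kappa+|a|^2\ \text{ where }\chi=1,\qquad\tilde h_-\ge c_0-\delta>\kappa+\delta\ \text{ elsewhere.}$$
Put $A=\widehat D\cap\{\tilde h_-\le\kappa+\delta\}$. Near $A\cap\partial\widehat D$, the Euclidean gradient of $\tilde h_-$ is tangent to both $\widehat D$ and $\partial\widehat D$. Extend it to a gradient-like field tangent to $\widehat D$. Then $A$ is the closure of the ascending manifold of $c_i^-$, truncated at the level $\kappa+\delta$. Exactly one orbit in it converges to $c_i'$, and along this orbit it is transverse to the descending manifold of $c_i'$, which is locally $\{a=0\}$. Every other orbit crosses the level $\kappa+\delta$.

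These are the hypotheses of Morse's cancellation theorem in the local form of \cite{La}. Its conclusion is that, given any neighborhood $U$ of $A$, the function can be changed inside $U$ so as to have no critical point there. Let $h_-$ be the result of doing this for every $i$.

On $\widehat D$ we have $\tilde h_+\ge\kappa+2\delta$. Indeed, where $\chi=1$ and $\rho\le\frac12$, we have $\tilde h_+\ge\mu(\rho)+\rho\ge\mu(\delta)+\delta$, and elsewhere $\tilde h_+\ge c_0$. So we can take $U$ relatively compact in $\operatorname{int}X\setminus Z$, with
$$\tilde h_-<\kappa+\tfrac32\delta<\tilde h_+\quad\text{on }\overline U.$$
Since $h_-$ has no critical point in $U$, its maximum on $\overline U$ is attained on the frontier. Hence $h_-<\tilde h_+$ on $U$.

\smallskip
{\bf Step 3.} The construction is symmetric under changing the signs of $\phi_0$ and $y$ and exchanging $a$ with $b$. So we obtain in the same way a function $h_+$ without critical points, by changing $\tilde h_+$ near the extensions of the $D_i^+$. The $2r$ extended discs are disjoint, so we can take all the neighborhoods $U$ disjoint. Then $h_-<h_+$ on $X\setminus Z$. Put $\phi=\frac12(h_++h_-)$, and rescale $s$ to have length $\frac12(h_+-h_-)$. Nothing has changed near $Z$. The bounds in {\bf i} hold because $h_\pm$ have no interior extremum off $Z$.
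\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec5}

We work in $Y=ST^*(M\setminus\{o\})$, so that $N=n-1$.

\subsection{The moving front}
On the unit sphere bundle $E$ of $V$, consider the generating family
$$f(q,v)=\phi(q)+\langle s(q),v\rangle .$$
For $t\in[-2,2]$, let $H_t=f^{-1}(t)$, and let $\Lambda_t$ be the set of fiberwise critical points of $f$ in $H_t$. We map it to $Y$ by $d_qf$.

The fiberwise critical set $C=\{s(q)\in\RM v\}$ is cut out transversally. Hence $\Lambda_t$ is an immersed Legendrian wherever $f|_C$ is regular. Above $X\setminus Z$, the set $C$ has two sheets, on which $f=h_\pm$. So there $\Lambda_t$ is the lift of the disjoint regular hypersurfaces $\{h_\pm=t\}$. In particular
$$\Lambda_{-2}=\Lout,\qquad\Lambda_2=\Lin .$$

Near $Z$, we parametrize $C$ by $y=\rho v$ with $\rho\in\RM$. At $\rho=0$,
$$d(f|_C)=d\phi|_{TZ}+(1+\langle\partial_y\phi,v\rangle)\,d\rho,\qquad d_qf=(d\phi|_{TZ},\ \partial_y\phi+v).$$
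By Proposition \ref{function} {\bf ii}, above a point of $Z$ other than the $z_i$, the first form does not vanish and the direction of the second determines $v$. So $\Lambda_t$ is a Legendrian isotopy, except at time $t=0$ above the points $z_i$.

\subsection{The accidents}
Near $z_i$, write $y=(y_1,y')$ and $v=(v_1,v')$. The equation of $H_t$ is $Q+(2+v_1)y_1+\langle y',v'\rangle=t$. Put
$$\theta_1=-\frac{1+2v_1}{2+v_1},\quad\theta'=-\frac{\sqrt3\,v'}{2+v_1},\quad u=3y_1+2(Q-t),\quad\eta=\sqrt3\,y'.$$
The map $v\mapsto\theta=(\theta_1,\theta')$ is a diffeomorphism of $S^{d-1}$, and $(w,\eta,u)$ are coordinates on $M$, depending on $t$. The equation becomes
$$u=(t-Q)\,\theta_1+\langle\eta,\theta'\rangle .$$
Thus $\Lambda_t$ lies locally in $J^1(\RM^{n-1})\subset ST^*\RM^n$, and the right-hand side is a generating family for it. We index the components of $\theta'$ and $\eta$ by $2,\dots,d$.

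Near every $z_i$, we perturb $H_t$ into the hypersurface $u=F_t$, where
$$F_t(w,\eta;\theta)=(t-Q+\eps\gamma\,\theta_2)\,\theta_1+\langle\eta,\theta'\rangle .$$
Here $\gamma(t,w,\eta)$ is a cut-off function, equal to $1$ near the origin, and $\eps>0$ is small. We keep the notation $H_t$, $\Lambda_t$. Transversality and embeddedness are open conditions, so for small $\eps$ they can fail only where $\gamma=1$. From now on we set $\gamma=1$.

\begin{lem}\label{flip}
The perturbed family is a Legendrian isotopy except at $t=\pm\eps$. At $t=-\eps$ it undergoes $r$ disjoint surgeries of index $k+1$. With time reversed, it does the same at $t=\eps$.
\end{lem}

\begin{proof}
{\em There are no double points.} Since $\partial_\eta F_t=\theta'$, a double point would come from two fiberwise critical points $(\pm\theta_1,\theta')$, with $\theta_1\ne0$, above the same $(w,\eta)$. Equality of the values gives $t-Q+\eps\theta_2=0$. The gradient of $F_t$ in $\theta\in\RM^d$ is $(t-Q+\eps\theta_2,\ \eta+\eps\theta_1e_2)$, and it is proportional to $\theta$. Its first component vanishes, so it is zero. Hence $\eta=-\eps\theta_1e_2$ for both signs of $\theta_1$, which is impossible.

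\smallskip
{\em Transversality fails at two points.} It fails when some nonzero vertical vector $\zeta$ at a fiberwise critical point satisfies $d(\zeta F_t)=0$. The $\eta$-derivative gives $d\theta'(\zeta)=0$, so $\theta_1=0$ and $\zeta=\partial_{\theta_1}$. Write $\theta'=\sqrt{1-\theta_1^2}\,\vartheta$ with $\vartheta\in S^{d-2}$. Then
$$\partial_{\theta_1}F_t=t-Q+\eps\vartheta_2-\theta_1\langle\eta,\vartheta\rangle+O(\theta_1^2).$$
This function vanishes together with its differential only if $w=0$, $\vartheta=\pm e_2$, $t=\mp\eps$ and $\langle\eta,\vartheta\rangle=0$. Criticality in $\vartheta$ then gives $\eta=0$.

\smallskip
{\em Each of these points is a surgery.} Near $\theta=e_2$, use the coordinates $\theta_1$ and $\theta''=(\theta_3,\dots,\theta_d)$. The partial Legendre transform in $(\eta_3,\dots,\eta_d)$ takes $\Lambda_t$ to the Legendrian generated by
$$\widetilde F_t=(t-Q+\eps\theta_2)\,\theta_1+\eta_2\theta_2,\qquad\theta_2=\sqrt{1-\theta_1^2-|\theta''|^2},$$
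with base variables $(w,\eta_2,\theta'')$ and the single fiber variable $\theta_1$. Up to terms of order at least $3$,
\begin{equation}\label{hess}
\partial_{\theta_1}\widetilde F_t=(t+\eps)-Q-\tfrac\eps2|\theta''|^2-\tfrac{3\eps}2\theta_1^2-\eta_2\theta_1 .
\end{equation}
So $\widetilde F_{-\eps}$ has an $A_2$ point at the origin. By versality, a change of fiber variable gives $\widetilde F_t=\tau^3/3-g_t\tau+c_t$, where $g_t$ and $c_t$ are functions on the base. The term $c_t$ is removed by a change of contact chart. Moreover $\partial_{\theta_1}\widetilde F_t$ is a positive multiple of $g_t-\tau^2$. The quadratic form in \eqref{hess} is nondegenerate and has $k+1$ positive squares. Therefore $g_{-\eps}$ has a Morse point with $k+1$ positive squares on its zero level, and $\partial_tg_t>0$. By the Morse lemma with a parameter, this is the model \eqref{model} with $\lambda=k+1$.

Finally, $F$ is invariant under
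\begin{equation}\label{sym}
(t,a,b,\eta,\theta)\longmapsto(-t,b,a,-\eta,-\theta),
\end{equation}
which exchanges the two points.
\end{proof}

So $\Lambda_0$ is obtained from $\Lout$, and also from $\Lin$, by an isotopy and $r$ surgeries of index $k+1$. Let $\beta_i^-$ and $\beta_i^+$ be the two families of belt spheres in $\Lambda_0$.

\subsection{One system of spheres for both families}

\begin{lem}\label{spheres}
There are disjoint, formally fillable, framed $(k+1)$-spheres $\sigma_1,\dots,\sigma_r\subset\Lambda_0$ such that both matrices $(\sigma_j\cdot\beta_i^\pm)$ are invertible over $\ZM$, and such that surgery along the $\sigma_j$ gives a simply connected manifold.
\end{lem}

\begin{proof}
{\bf The case $d\ge4$.} Close up the trace of either family of surgeries with a ball. We get a manifold $W_\pm$, bounded by $\Lambda_0$, with the homotopy type of a wedge of $r$ spheres of dimension $k+1$. It is built on $\Lambda_0$ with handles of index at least $n-k-1\ge k+3$. So $\Lambda_0$ is $k$-connected and $H_{k+1}(\Lambda_0)\to H_{k+1}(W_\pm)$ is an isomorphism. Represent a basis of $H_{k+1}(\Lambda_0)$ by disjoint embedded spheres $\sigma_j$. Both matrices are then invertible.

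By the Gysin sequence, $E$ is $(n-2)$-connected, so $\sigma_j$ bounds a singular disc in $E$. Trivializations of $TE$ and $\mathcal N$ over this disc give a stable framing of $\sigma_j$ in $\Lambda_0$. The normal bundle has rank $k+d-2>\dim\sigma_j$, so this comes from a genuine framing. Lemma \ref{gauss} applies. The spheres have codimension at least $3$, so the surgered manifold is simply connected.

\smallskip
{\bf The case $d=2$.} The bundle $V$ is trivialized by $s$ over $\partial X$. Extend $V$ trivially over $B$, and extend $\phi$ by $0$. Extend $s$ with constant direction, so that $|s|$ has a single critical point in $B$, a maximum. The $H_t$ then form a smooth isotopy of closed hypersurfaces in the extended circle bundle $E$. The hypersurfaces $H_{\pm2}$ are doubles of $B$, so we may identify all the $H_t$ with $S^n$.

The fibers of $E$ are oriented, and $\Lambda_t$ divides $H_t$ into the two regions where they cross $H_t$ in one direction or the other. Let $\Omega_t$ be the region given near $z_i$ by
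$$(\theta_2\partial_{\theta_1}-\theta_1\partial_{\theta_2})F_t\ge0 .$$
It is the same region for all $i$, because the trivializations of $V$ in Lemma \ref{discs} are oriented. The regions $\Omega_{\pm2}$ are balls. By \eqref{hess}, $\Omega_t$ acquires $r$ handles of index $k+1$ as $t$ increases through $-\eps$, and their belt spheres are the $\beta_i^-$. The symmetry \eqref{sym} preserves the vector field $\theta_2\partial_{\theta_1}-\theta_1\partial_{\theta_2}$. So the {\em same} region acquires $r$ handles of index $k+1$ as $t$ decreases through $\eps$, with belt spheres $\beta_i^+$.

Thus $\Omega_0\subset S^n$ is, in two ways, a ball with $r$ handles of index $k+1$, and $\partial\Omega_0=\Lambda_0$. The cores have codimension $k+1\ge3$, so the complement of $\Omega_0$ is simply connected. Remove a ball from this complement. We obtain a simply connected cobordism from $\Lambda_0$ to $S^{n-1}$, with simply connected ends, whose homology relative to $\Lambda_0$ is $\ZM^r$, concentrated in degree $k+2\le n-2$. By Smale's theorem \cite{Sm}, it consists of $r$ handles of index $k+2$.

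Let the $\sigma_j$ be their framed attaching spheres. Surgery along them gives $S^{n-1}$. The union of $\Omega_0$ and these handles is a ball, so the $\sigma_j$ form a basis of $H_{k+1}(\Omega_0)$. Hence both matrices are invertible.

It remains to check formal fillability. Here $\mathcal N$ is trivial. Its two summands correspond to the normal of $H_0$ in $E$ and the normal of $\Lambda_0$ in $H_0$, and the latter is the radial direction of the core. So the trivialization of $TE|_{\sigma_j}$ in Lemma \ref{gauss} extends over the core of the handle. As $k+2<n$, the core generically misses the fiber over $o$, and Lemma \ref{gauss} applies.
\end{proof}

\subsection{End of the proof}
We have $3\le k+1\le N-2$. By Lemma \ref{hp}, the $\sigma_j$ bound disjoint surgery discs of index $k+2$ in $Y$. Let $\Lambda''$ be the result of the surgeries on $\Lambda_0$ along these discs. Proposition \ref{cancel}, applied to the belt spheres $\beta_i^-$, shows that $\Lambda''$ is Legendrian isotopic to $\Lout$ in $Y$. Applied to the $\beta_i^+$, it shows that $\Lambda''$ is Legendrian isotopic to $\Lin$ in $Y$. This proves Theorem \ref{thm3}. \qed

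\end{document}
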